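\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[The endpoint along the primes]{The endpoint in the ergodic and Wiener-Wintner theorems along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pointwise ergodic theorem along the primes and its Wiener-Wintner extension hold in $L^r$ for $r>1$ and fail in $L^1$. We locate the threshold: they hold in $L(\log\log^* L)^a$ if and only if $a\geq 1$, where $\log^*$ is the iterated logarithm. We also prove that the maximal function along the primes is of restricted weak type $(1,1)$.
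\end{abstract}

\maketitle

\section{Introduction}
Let $(X,\mathcal{X},\mu,T)$ be a measure preserving system with $\mu(X)=1$, and write $e(t)=e^{2\pi i t}$. For every $f\in L^1(\mu)$, the theorem of Wiener and Wintner~\cite{WW} provides a single set of full measure on which the averages
$$
\frac1N\sum_{n=1}^N e(n\alpha)\cdot f(T^nx)
$$
converge for all $\alpha\in\R$. Lesigne~\cite{L} replaced $n\alpha$ by an arbitrary real polynomial. Frantzikinakis~\cite{F} showed that, for totally ergodic systems and functions orthogonal to the quasi-eigenfunctions of level $k$, these averages tend to zero uniformly over the polynomials of degree at most $k$. None of these results needs more than integrability of $f$. The reason is that Birkhoff's theorem controls the error made in approximating $f$ by a bounded function, for all bounded weights at once (see \cite[Proposition~2.1]{F}).

Along the primes this approximation step breaks down. Throughout, the letter $p$ denotes a prime, $\pi(N)$ is the number of primes up to $N$, and for $N\geq 2$ we let
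$$
A_Nf(x)=\frac{1}{\pi(N)}\sum_{p\leq N}f(T^px).
$$
The basic facts are as follows.

\begin{theorem}\label{T:known}
(i) {\bf (Bourgain~\cite{B}, Wierdl~\cite{Wi})} If $f\in L^r(\mu)$ for some $r>1$, then $A_Nf$ converges a.e.

(ii) {\bf (Fornal, Fragkos, Krause, Lacey, Mousavi, Sun~\cite{FFKLMS})} If $f\in L^r(\mu)$ for some $r>1$, then for a.e. $x\in X$ the limit
\begin{equation}\label{E:WW}
\lim_{N\to\infty}\frac{1}{\pi(N)}\sum_{p\leq N}e(p\alpha)\cdot f(T^px)
\end{equation}
exists for every $\alpha\in\R$.

(iii) {\bf (LaVictoire~\cite{La2})} Both statements are false for $r=1$.
\end{theorem}

This leaves the problem of finding how much integrability is really needed. Trojan~\cite{T} proved that $(i)$ holds in $L(\log L)^2(\log\log L)$. Lacey, Mousavi, and Rahimi~\cite{LMR} obtained sparse bounds that save one of the logarithms under the generalized Riemann hypothesis. We show that the answer is far closer to $L^1$ than these results suggest.

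\begin{definition}
For $t\geq 0$ let $\log^*t$ be the number of times that $\log$ has to be applied to $t$ in order to reach a number that is at most $1$. Set
$$
\Phi(t)=t\cdot\log(e+\log^*t).
$$
We write $f\in L\log\log^*L$ if $\int\Phi(|f|)\,d\mu<\infty$.
\end{definition}

This class contains $L\log L$, $L\log\log L$, and all further classes in that sequence. Our main result is unconditional:

\begin{theorem}\label{T:main}
Let $(X,\mathcal{X},\mu,T)$ be a measure preserving system.

(i) There is an absolute constant $C$ such that for all measurable $f$, all $E\in\mathcal{X}$, and all $\lambda>0$ we have
\begin{gather}
\label{E:max}\mu\Big(\sup_N A_N|f|>\lambda\Big)\leq C\int\Phi\big(|f|/\lambda\big)\,d\mu,\\
\label{E:restricted}\mu\Big(\sup_N A_N\one_E>\lambda\Big)\leq C\mu(E)/\lambda.
\end{gather}

(ii) If $f\in L\log\log^*L$, then for a.e. $x\in X$ the limit \eqref{E:WW} exists for every $\alpha\in\R$. In particular, $A_Nf$ converges a.e.
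\end{theorem}

The proof of $(ii)$ shows that the truncations of $f$ approximate its averages uniformly over all weights bounded by $1$. So any Wiener-Wintner theorem along the primes that holds for all bounded functions, whatever its family of bounded weights, extends to $L\log\log^*L$.

Our second result shows that the function $\log\log^*$ is not an artifact of the method:

\begin{theorem}\label{T:counter}
Let $\omega\colon[0,\infty)\to[1,\infty)$ be nondecreasing, with
$$
\omega(t)=o\Big(\frac{\log\log^*t}{\log\log\log^*t}\Big)\quad\text{as }t\to\infty.
$$
Then there exist an ergodic system and a function $F\geq 0$ such that $\int F\,\omega(F)\,d\mu<\infty$ and $\limsup_{N\to\infty}A_NF(x)=\infty$ for a.e. $x$.
\end{theorem}

Hence the ergodic and Wiener-Wintner theorems along the primes hold in $L(\log\log^*L)^a$ exactly when $a\geq 1$. A factor $\log\log\log^*t$ separates Theorems~\ref{T:main} and~\ref{T:counter}, and we do not know on which side it belongs.

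Section~2 contains the proof of Theorem~\ref{T:main}. We first replace the primes by a sieve majorant and apply an $L^2$ argument of the kind used for sparse sequences in \cite{UZ}, \cite{La1}, and \cite{C}. We then show that the part of $f$ of height $H$ only feels the primes up to a power of $\log H$. The main new point is Proposition~\ref{P:key}: the contributions of a range of heights that spans a whole exponential can be treated as one supermartingale, and so they satisfy a weak type $(1,1)$ inequality. The ranges are then added up as in \cite{SW}. In Section~3 we prove Theorem~\ref{T:counter}. The use of thickened sets of residues there goes back to Buczolich and Mauldin~\cite{BM} and to \cite{La2}. We arrange such sets along a decision tree in order to keep their number small.

\section{Proof of the maximal inequality}

We write $Y\lesssim Z$ if $Y\leq CZ$ for an absolute constant $C$. For a finite set $I$, the average over $y\in I$ is denoted by $\E_{y\in I}$. The mean of a periodic function on $\Z$ is denoted by $\E$, or by $\E_\rho$ if the variable is $\rho$. For $f\colon\Z\to[0,\infty)$ and $n\geq1$ let
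$$
P_nf(x)=\frac{n}{2^n}\sum_{2^{n-1}<p\leq 2^n}f(x+p).
$$
The problem transfers to these operators.

\begin{proposition}\label{P:reduction}
Theorem~\ref{T:main} follows if there is an absolute constant $C$ such that, for every finitely supported $f\colon\Z\to[0,\infty)$,
\begin{equation}\label{E:discrete}
\Big|\Big\{x\in\Z\colon\sup_nP_nf(x)>C\Big\}\Big|\lesssim\sum_x\Phi(f(x)),
\end{equation}
and if the right side can be replaced by $\norm{f}_1$ when $f$ takes only one nonzero value.
\end{proposition}
\begin{proof}
If $2^{n-1}<N\leq2^n$, then Chebyshev's bounds give
$$
\frac1{\pi(N)}\sum_{p\leq N}f(x+p)\lesssim\sum_{m\leq n}\frac nm\,2^{m-n}P_mf(x)\lesssim\sup_mP_mf(x).
$$
Also $\Phi(ct)\leq C_c\Phi(t)$ for every $c>0$. After rescaling $f$ we get \eqref{E:max} and \eqref{E:restricted} for the shift on $\Z$. To pass to a general system, restrict to $N\leq N_0$, apply these bounds to the sequence $|f(T^mx)|$, $0\leq m\leq L+N_0$, and integrate in $x$. Then divide by $L$, let $L\to\infty$, and finally let $N_0\to\infty$.

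Now let $f\in L\log\log^*L$ and $f_H=f\cdot\one_{|f|\leq H}$. The functions $\sup_NA_N|f-f_H|$ decrease with $H$. By \eqref{E:max} they tend to $0$ in measure, and hence a.e. They dominate the difference between the averages in \eqref{E:WW} for $f$ and for $f_H$, for all $N$ and $\alpha$. So $(ii)$ follows by applying Theorem~\ref{T:known}$(ii)$ to $f_H$ for $H=1,2,\ldots$
\end{proof}

For $z\geq2$ we let
$$
W(z)=\prod_{p\leq z}p,\qquad g(z)=\prod_{p\leq z}\Big(1-\frac1p\Big)^{-1},\qquad w(z,m)=g(z)\cdot\one_{(m,W(z))=1}.
$$
The function $w(z,\cdot)$ has mean $1$. We use the estimates of Chebyshev and Mertens freely, in particular $W(z)\leq4^z$ and $g(z)\asymp\log z$. The latter implies that
\begin{equation}\label{E:dominate}
w(z',m)\lesssim w(z,m)\quad\text{whenever }z\leq z'\leq z^{120}.
\end{equation}
We need the following form of Brun's pure sieve.

\begin{lemma}\label{L:sieve}
For each $p\leq z$ let $\Omega_p$ be a set of at most $\kappa$ residue classes modulo $p$. Let $S$ be the set of integers that avoid all these classes, and let $J$ be an arithmetic progression with $L$ terms and difference coprime to $W(z)$. Then for every integer $r\geq1$ we have
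$$
\big||S\cap J|-L\cdot\E\one_S\big|\leq g(z)^{3\kappa}\big(2e^{-r}L+z^r\big).
$$
\end{lemma}
\begin{proof}
Let $t(m)$ be the number of $p\leq z$ with $m\in\Omega_p$, and let $e_j(m)=\binom{t(m)}{j}$. The Bonferroni inequalities give
$$
\Big|\one_S-\sum_{j<r}(-1)^je_j\Big|\leq e_r.
$$
By the Chinese remainder theorem, $\sum_{m\in J}e_j(m)$ differs from $L\cdot\E e_j$ by at most $(\kappa z)^j/j!$. So the left side in the lemma is at most $2L\cdot\E e_r+z^re^\kappa$. With $\sigma=\sum_{p\leq z}1/p$ we have $\E e_r\leq(\kappa\sigma)^r/r!\leq e^{-r}e^{e\kappa\sigma}$. It remains to note that $e^\sigma\leq g(z)$ and $e\leq g(z)^2$.
\end{proof}

The next lemma bounds the primes by a sifted set plus a kernel with very small autocorrelation. The majorant is a smoothed Selberg weight, as in \cite{GT}.

\begin{lemma}\label{L:kernel}
Let $n$ be sufficiently large, $N=2^n$, and $z=n^{30}$. There is a real function $K_n$ supported on $[1,N]$ such that for $f\geq0$
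\begin{equation}\label{E:majorant}
P_nf(x)\lesssim\Big|\sum_mK_n(m)f(x+m)\Big|+\frac1N\sum_{m=1}^Nw(z,m)f(x+m),
\end{equation}
and
\begin{equation}\label{E:auto}
\sum_mK_n(m)^2\lesssim\frac nN,\qquad\Big|\sum_mK_n(m)K_n(m+h)\Big|\lesssim\frac{1}{n^{10}N}\quad(h\neq0).
\end{equation}
\end{lemma}
\begin{proof}
Write $w(m)=w(z,m)$ and $g=g(z)$. Let $R=N^{1/10}$ and let $Q$ be the product of the primes in $(z,R]$. Fix a smooth $\eta\colon\R\to[0,1]$ supported on $[-1,1]$ with $\eta(0)=1$. With $\mu(d)$ denoting the M\"obius function, set
$$
\sigma(m)=\sum_{d\mid(m,Q)}\mu(d)\,\eta\Big(\frac{\log d}{\log R}\Big),\qquad v=\frac{\log R}{\log z}\,\sigma^2,\qquad u=v-\E v.
$$
We define $K_n=N^{-1}w\,u\,\one_{[1,N]}$.

{\bf First step.} We bound two moments of $v$. Write $\eta(s)=\int\chi(t)e^{-its}\,dt$ with $\chi$ a Schwartz function. Then
$$
\sigma(m)=\int\chi(t)\prod_{p\mid(m,Q)}\big(1-p^{-it/\log R}\big)\,dt.
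$$
For $j=2,4$, the mean of the $j$-th power of the modulus of the product equals
$$
\prod_{p\mid Q}\Big(1-\frac1p+\frac{|1-p^{-it/\log R}|^j}{p}\Big)\lesssim\frac{\log z}{\log R}\exp\Big(8\sum_{p\leq R}\frac1p\min\Big(2,\frac{|t|\log p}{\log R}\Big)\Big).
$$
Splitting the last sum at $p=R^{1/(1+|t|)}$ shows that it is $O(\log(2+|t|))$. By Minkowski's inequality $\E\sigma^j\lesssim\log z/\log R$, so
\begin{equation}\label{E:moments}
\E v\lesssim1,\qquad\E v^2\lesssim\log R/\log z.
\end{equation}
If $N/2<p\leq N$, then $\sigma(p)=1$ and $w(p)v(p)\gtrsim n$. Since $wv\geq0$ everywhere and $wv=wu+w\,\E v$, this gives \eqref{E:majorant}.

{\bf Second step.} We show that for $0<|h|\leq N$
\begin{equation}\label{E:cov}
|\E_m\,u(m)u(m+h)|\lesssim n^{-12}.
\end{equation}
We have $\sigma(m)^2=\sum_{D\mid Q}\theta_D\one_{D\mid m}$ with $|\theta_D|\leq\prod_{p\mid D}3$. The covariance of $\one_{D\mid m}$ and $\one_{D'\mid m+h}$ vanishes if $(D,D')=1$, and its modulus is always at most $(D,D',h)/(DD')$. Summing over a common prime factor of $D$ and $D'$, we bound the left side of \eqref{E:cov} by a constant times
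$$
n^2\sum_{p\mid Q}\frac{(p,h)}{p^2}\prod_{p'\leq R}\Big(1+\frac{15}{p'}\Big)\lesssim n^2\cdot\frac nz\cdot n^{15}.
$$
Here we used that $h$ has at most $n$ prime factors. This proves \eqref{E:cov}.

{\bf Third step.} Let $J\subset[1,N]$ be an interval and $|h|\leq N$. Expanding the squares, we write $u(m)u(m+h)$ as a combination of $O(R^4)$ indicator functions of residue classes, with coefficients $O(n^2)$. Their moduli have the form $D=[d_1,d_2,d_3,d_4]$ with $d_i\mid Q$, so they are coprime to $W(z)$, and the sum of $1/D$ over all terms is $O(n^{15})$. We apply Lemma~\ref{L:sieve} in each class, with $\kappa=2$ and $r=\lceil\sqrt n\rceil$. The total error is
$$
\lesssim g^8\big(e^{-\sqrt n}n^{17}N+n^2R^4z^r\big)\lesssim n^{-10}N.
$$
Hence
\begin{multline*}
\sum_{m\in J}w(m)w(m+h)u(m)u(m+h)=\\
|J|\cdot\E_m\big(w(m)w(m+h)\big)\cdot\E_m\big(u(m)u(m+h)\big)+O(n^{-10}N).
\end{multline*}
The first mean is at most $g\lesssim\log z$. Using \eqref{E:moments} for $h=0$ and \eqref{E:cov} for $h\neq0$, we get \eqref{E:auto}.
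\end{proof}

We now set up the model operator. For $k\geq0$ let
$$
z_k=2^{2^k},\quad s_k=z_k^2=z_{k+1},\quad W_k=W(z_k),\quad w_k(m)=w(z_k,m).
$$
Then $W_k\leq2^{s_k}$ and $g(z_k)\asymp2^k$.

We use the three usual dyadic grids on $\Z$. For $j\in\{0,1,2\}$, the $j$-th grid consists of the intervals $\Z\cap2^n\big([0,1)+m+(-1)^nj/3\big)$ with $m\in\Z$ and $n\geq0$. Each grid is nested. Any set of diameter at most $2^n$ lies in an interval of length $2^{n+2}$ from one of the grids. Once a grid is fixed, $I_n(x)$ denotes its interval of length $2^n$ that contains $x$, and
$$
Mf(x)=\sup_n\E_{y\in I_n(x)}|f(y)|.
$$
The operator $M$ is of weak type $(1,1)$ and bounded on $\ell^2$.

In an interval of length at least $W_k$, every class modulo $W_k$ has at most twice its expected share. So if $\Psi(\rho,x)\geq0$ has period $W_k$ in $\rho$, and is constant in $x$ on grid intervals of length $2^{s_k}$, then
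\begin{equation}\label{E:transfer}
\sum_x\Psi(x,x)\leq2\sum_x\E_\rho\Psi(\rho,x).
\end{equation}

The following proposition shows that each range of heights can be paired with one fixed sifted set, whatever the scale.

\begin{proposition}\label{P:model}
Let $f\geq0$ be finitely supported. For $l\geq0$ let $f_l=f\cdot\one_{2^{s_l}<f\leq2^{s_{l+1}}}$, and for each grid let
$$
U(x)=\sup_n\sum_{l\colon s_l\leq n}\E_{y\in I_n(x)}\,w_l(y-x)f_l(y).
$$
Then, outside a set of $O(\norm{f}_1)$ integers, $\sup_nP_nf(x)$ is at most a constant times $1$ plus the sum of the three functions $U(x)$.
\end{proposition}
\begin{proof}
We call a set of $O(\norm{f}_1)$ integers negligible.

{\bf First step.} We remove the primes. By the Hardy-Littlewood inequality, outside a negligible set we have
\begin{equation}\label{E:HL}
\sum_{|y-x|\leq L}f(y)\leq L\quad\text{for all }L\geq1.
\end{equation}
For such $x$ we have $P_nf(x)\leq n$, so only large $n$ matter. The set of $x$ such that $f(x+p)>2^n/n$ for some $n$ and some $p\leq2^n$ is also negligible, because its size is at most
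$$
\sum_y\ \sum_{n\colon2^n/n<f(y)}\pi(2^n)\lesssim\norm{f}_1.
$$
Let $f^{(n)}$ be the restriction of $f$ to the points $y$ with
$$
f(y)\leq2^n/n\quad\text{and}\quad\sum_{|y'-y|\leq2^n}f(y')\leq2^{n+1}.
$$
Outside these two negligible sets we have $P_nf(x)=P_nf^{(n)}(x)$ for all $n$. By \eqref{E:auto},
$$
\sum_n\sum_x\Big|\sum_mK_n(m)f^{(n)}(x+m)\Big|^2\lesssim\sum_y\sum_n\Big(\frac{n}{2^n}f(y)^2\one_{f(y)\leq2^n/n}+\frac{f(y)}{n^{10}}\Big)\lesssim\norm{f}_1,
$$
where $n$ runs over the range of Lemma~\ref{L:kernel}. We apply \eqref{E:majorant} to $f^{(n)}$ and conclude that, outside a negligible set, for all large $n$
$$
P_nf(x)\lesssim1+2^{-n}\sum_{m=1}^{2^n}w(n^{30},m)f(x+m).
$$
If $s_k\leq n+2<s_{k+1}$, then $z_k\leq n^{30}\leq z_k^{120}$, and by \eqref{E:dominate} we may replace $w(n^{30},m)$ by $w_k(m)$. Moreover, $[x,x+2^n]\subset I_{n+2}(x)$ for one of the grids. So it remains to fix a grid and to show that, outside a negligible set,
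\begin{equation}\label{E:goal}
\E_{y\in I_n(x)}w_k(y-x)f(y)\lesssim1+U(x)\quad\text{whenever }s_k\leq n<s_{k+1}.
\end{equation}

{\bf Second step.} We split $f$ by height. We may assume that $Mf(x)\leq1$. Then $f\leq2^n$ on $I_n(x)$, so $f_l$ vanishes on $I_n(x)$ for $l>k$. The part of $f$ where $f\leq2^{s_0}$ contributes $O(1)$ to \eqref{E:goal}, since the average of $w_k(y-x)$ over $I_n(x)$ is at most $2$. For $i\geq3$ let
$$
D_i=w_{i+1}-w_i,\qquad F_i=\sum_{l\leq i-3}f_l,
$$
and note that $F_i\leq2^{z_{i-1}}$. We have
$$
w_k(y-x)\sum_{l\leq k}f_l(y)=\sum_{l\leq k}w_{\min(k,l+3)}(y-x)f_l(y)+\sum_{i=3}^{k-1}D_i(y-x)F_i(y).
$$
By \eqref{E:dominate}, the first sum contributes $O(U(x))$. The second contributes at most $\sum_{i\geq3}R_i(x)$, where
$$
R_i(x)=\sup_{n\geq s_{i+1}}\big|\E_{y\in I_n(x)}D_i(y-x)F_i(y)\big|.
$$
We claim that
\begin{equation}\label{E:Ri}
\sum_{x\colon Mf(x)\leq1}R_i(x)^2\lesssim\frac{2^i}{z_{i-1}}\norm{f}_1.
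\end{equation}
The square roots of the numbers $2^i/z_{i-1}$ are summable. So \eqref{E:Ri} implies that $\sum_iR_i\leq1$ outside a negligible set, and \eqref{E:goal} follows.

{\bf Third step.} We prove \eqref{E:Ri}. Take the maximal grid intervals of length at least $2^{s_{i+1}}$ on which the average of $f$ exceeds $1$. Cover the rest of $\Z$ by grid intervals of length $2^{s_{i+1}}$. This gives a partition $\mathcal{J}$ of $\Z$ such that the average of $f$ on each $J\in\mathcal{J}$ is at most $2$. Let $G_\rho$ be the function whose value on $J$ is
$$
G_\rho(J)=\E_{y\in J}D_i(y-\rho)F_i(y).
$$
If $Mf(x)\leq1$ and $n\geq s_{i+1}$, then $I_n(x)$ is a union of intervals from $\mathcal{J}$. So for such $x$ we have $R_i(x)^2=\Psi(x,x)$, where
$$
\Psi(\rho,x)=\sup_{n\geq s_{i+1}}\big|\E_{y\in I_n(x)}G_\rho(y)\big|^2.
$$
By \eqref{E:transfer} and the $\ell^2$ bound for $M$, the left side of \eqref{E:Ri} is
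$$
\lesssim\sum_{J\in\mathcal{J}}|J|\cdot\E_\rho G_\rho(J)^2.
$$

Let $B$ be the set of primes in $(z_i,z_{i+1}]$, so that $\sum_{p\in B}1/p\lesssim1$. Let $c(h)$ be the number of $p\in B$ that divide $h$, and let $\mathfrak{S}_i(h)=\E_\rho w_i(\rho)w_i(\rho+h)\lesssim2^i$. By the Chinese remainder theorem,
$$
\E_\rho D_i(\rho)D_i(\rho+h)=\mathfrak{S}_{i+1}(h)-\mathfrak{S}_i(h).
$$
Furthermore, $\mathfrak{S}_{i+1}(h)$ is $\mathfrak{S}_i(h)$ times a product over $p\in B$, whose factor at $p$ is $p/(p-1)$ if $p\mid h$ and lies in $[0,1]$ otherwise. So $\mathfrak{S}_{i+1}(h)-\mathfrak{S}_i(h)\leq C2^ic(h)/z_i$. Since $F_i\geq0$, we get
$$
\E_\rho G_\rho(J)^2\lesssim\frac{2^i}{z_i}\,\E_{y,y'\in J}F_i(y)F_i(y')c(y-y').
$$
Considering separately the cases $c\leq z_{i-1}$ and $c>z_{i-1}$, and recalling that $F_i\leq2^{z_{i-1}}$, we see that
$$
F_i(y)c(y-y')\leq z_{i-1}f(y)+4^{c(y-y')}.
$$
The average of the last term over $y\in J$ is at most $2\prod_{p\in B}(1+3/p)\lesssim1$. Therefore
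$$
\E_\rho G_\rho(J)^2\lesssim\frac{2^iz_{i-1}}{z_i}\,\E_{y'\in J}f(y').
$$
As $z_i=z_{i-1}^2$, summing over $J$ gives \eqref{E:Ri}.
\end{proof}

If the residue of $x$ were independent of its position, then $U$ would be the maximal function of a supermartingale, and it would be of weak type $(1,1)$. This independence fails, since the residue of $x$ modulo a large $W_l$ determines its position at small scales. The key proposition says that the failure is harmless as long as the index $l$ varies by less than one exponential. Upcrossings reduce the problem to a few scales, and at those scales the dependence cannot be detected by polynomials of low degree.

\begin{proposition}\label{P:key}
Let $a$ be sufficiently large and $a\leq b\leq2^{a/3}$. Let $h_a,\ldots,h_b\geq0$ be finitely supported functions on $\Z$, let $h=\sum_lh_l$, and for a fixed grid let
$$
u_n(\rho,x)=\sum_{\substack{a\leq l\leq b\\ s_l\leq n}}\E_{y\in I_n(x)}\,w_l(y-\rho)h_l(y).
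$$
Then for every $\lambda>0$ we have
$$
\Big|\Big\{x\colon\sup_nu_n(x,x)>\lambda\Big\}\Big|\lesssim\norm{h}_1/\lambda.
$$
\end{proposition}
\begin{proof}
By homogeneity we can take $\lambda=4$. Choose $n^*\geq s_b$ such that $u_n\leq1$ everywhere for $n\geq n^*$. Let $m$ be the product of the uniform probability measure on $\Z/W_b\Z$, in the variable $\rho$, and counting measure on $\Z$, in the variable $x$.

For fixed $\rho$, the average of $u_{n-1}(\rho,\cdot)$ over $I_n(x)$ is at most $u_n(\rho,x)$. So, as $n$ decreases from $n^*$ to $s_a$, the functions $u_n$ form a nonnegative supermartingale on each grid interval of length $2^{n^*}$. Also $\int u_n\,dm\leq\norm{h}_1$ for every $n$. Doob's inequality gives
\begin{equation}\label{E:Doob}
m\Big(\sup_nu_n>t\Big)\leq\norm{h}_1/t\quad\text{for }t\geq1/2,
\end{equation}
if we take $n^*$ so large that in fact $u_n\leq1/2$ for $n\geq n^*$, as we may. After a visit to $[0,2]$, the conditional probability of exceeding $4$ later is at most $1/2$. Hence, if $\mathcal{N}$ is the number of upcrossings from $[0,2]$ to $(4,\infty)$, then $m(\mathcal{N}\geq j)\leq2^{-j}\norm{h}_1$ for $j\geq1$, and
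\begin{equation}\label{E:up}
\int\mathcal{N}\,dm\leq\norm{h}_1.
\end{equation}

{\bf First step.} We reduce to at most $b$ scales. For $a\leq k<b$ let $T_k=[s_k,s_{k+1})$ and $S_k=u_{s_{k+1}-1}$. Let $T_b=[s_b,n^*]$ and $S_b=u_{n^*}\leq1$. Thus $S_k$ is the value of the supermartingale when it enters $T_k$. Consider the events
$$
\mathcal{E}_k=\Big\{(\rho,x)\colon S_k\leq2\ \text{ and }\ \max_{n\in T_k}u_n>4\Big\}.
$$
The event $\mathcal{E}_k$ depends only on $\rho$ modulo $W_k$ and on $I_{s_k}(x)$. Moreover $\sum_k\one_{\mathcal{E}_k}\leq\mathcal{N}$. By \eqref{E:transfer} and \eqref{E:up},
$$
\sum_{k=a}^b|\{x\colon(x,x)\in\mathcal{E}_k\}|\leq2\norm{h}_1.
$$
The set where $Mh>1$ also has size $O(\norm{h}_1)$. So it remains to bound the size of
$$
E=\Big\{x\colon Mh(x)\leq1\ \text{ and }\ \max_{a\leq k<b}S_k(x,x)>2\Big\}.
$$

{\bf Second step.} We smooth the maximum. Let $I$ run over the grid intervals of length $2^{s_a}$. For $x\in I$ the value $S_k(\rho,x)$ does not depend on $x$, and we denote it by $S_{k,I}(\rho)$. Put
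$$
Y_I(\rho)=\sum_{a\leq k<b}S_{k,I}(\rho)^b.
$$
If $x\in E\cap I$, then $1-e^{-Y_I(x)}\geq1/2$. On the other hand,
$$
1-e^{-Y_I(\rho)}\leq\one_{\max_kS_{k,I}(\rho)>1/2}+2^{1-b}\sum_{a\leq k<b}S_{k,I}(\rho).
$$
So \eqref{E:Doob} gives
$$
\sum_I|I|\cdot\E_\rho\big(1-e^{-Y_I(\rho)}\big)\lesssim\norm{h}_1.
$$
It therefore suffices to prove that
\begin{equation}\label{E:compare}
\sum_{I\colon I\cap E\neq\emptyset}|I|\cdot\Big|\E_{x\in I}\,e^{-Y_I(x)}-\E_\rho\,e^{-Y_I(\rho)}\Big|\lesssim\norm{h}_1.
\end{equation}

{\bf Third step.} We compare the two averages. The function $S_{k,I}$ is a nonnegative combination of functions $\rho\mapsto w_l(y-\rho)$ with $l\leq b$. The sum of the coefficients, which we call $m_k(I)$, is at most the average of $h$ over a grid interval that contains $I$ and has length $2^{s_{k+1}-1}$. Let $m(I)=\sum_{a\leq k<b}m_k(I)$. Then $\sum_I|I|\,m(I)\leq b\norm{h}_1$. If $I$ meets $E$, then $m_k(I)\leq1$ for every $k$, and so $m(I)\leq b$.

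Fix such an $I$ and an integer $j\geq1$, and write $g=g(z_b)$. The function $Y_I^j$ is a nonnegative combination of products of $\kappa=bj$ functions $w_l(y-\rho)$, and the sum of the coefficients is at most $m(I)^j$. Each product is a constant, not exceeding $g^\kappa$, times the indicator of a set as in Lemma~\ref{L:sieve} with $z=z_b$. We apply that lemma with $r=z_a$. Since $|I|=2^{r^2}$ and $2^b\leq r/2$, we have
$$
z_b^r/|I|=2^{2^br-r^2}\leq e^{-r}.
$$
With $G=g^{4b}$, we obtain
$$
\big|\E_{x\in I}Y_I(x)^j-\E_\rho Y_I(\rho)^j\big|\leq3e^{-r}\big(m(I)G\big)^j.
$$
Dividing by $j!$ and summing over $j\geq1$ gives
$$
\Big|\E_{x\in I}\,e^{-Y_I(x)}-\E_\rho\,e^{-Y_I(\rho)}\Big|\leq3e^{-r}\big(e^{m(I)G}-1\big)\leq3e^{-r}m(I)\,G\,e^{bG}.
$$
So the left side of \eqref{E:compare} is at most $3e^{-r+2bG}\norm{h}_1$. Finally, $g\lesssim2^b$ and $b^2\leq2^{2a/3}$. For large $a$ this implies that
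$$
2bG\leq2^{5b^2}\leq2^{2^a}=r,
$$
which proves \eqref{E:compare}.
\end{proof}

It remains to add up the ranges of heights.

\begin{proof}[Proof of Theorem~\ref{T:main}]
We verify the hypothesis of Proposition~\ref{P:reduction}. By Proposition~\ref{P:model}, it is enough to bound the size of $\{U>3\}$ for a fixed grid.

Let $k_0=0$, let $k_1$ be a sufficiently large constant, and let $k_{j+1}=\lfloor2^{k_j/3}\rfloor$ for $j\geq1$. Define $U_j$ in the same way as $U$, using only the indices $k_j\leq l<k_{j+1}$, and let $a_j$ be the sum of $\norm{f_l}_1$ over these indices. Then $U\leq\sum_{j\geq0}U_j$, and
\begin{equation}\label{E:weak}
|\{U_j>\lambda\}|\lesssim a_j/\lambda\quad\text{for all }\lambda>0.
\end{equation}
For $j\geq1$ this is Proposition~\ref{P:key}. For $j=0$ the weights are bounded by a constant, and it follows from the weak type bound for $M$.

If $f$ takes only one nonzero value, then at most one $U_j$ is nonzero, and \eqref{E:weak} gives $|\{U>3\}|\lesssim\norm{f}_1$.

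In general, let $V_j$ be the restriction of $U_j$ to the set where $(j+1)^{-2}<U_j\leq1$. By \eqref{E:weak} we have $\norm{V_j}_1\lesssim a_j\log(j+2)$. Since $\sum_{j\geq0}(j+1)^{-2}<2$, we get
$$
|\{U>3\}|\leq\sum_j|\{U_j>1\}|+\sum_j\norm{V_j}_1\lesssim\sum_ja_j\log(j+2).
$$
If a point $y$ contributes to $a_j$, then $f(y)>k_j$. As $k_{j+2}\geq2^{k_j}$, this forces $j\lesssim1+\log^*f(y)$. So the last sum is $\lesssim\sum_y\Phi(f(y))$, and \eqref{E:discrete} follows.
\end{proof}

\section{The counterexample}

We construct periodic functions with bounded mean and a large maximal function on a set of positive density, keeping track of their size. In this section $A_N$ refers to the shift on $\Z$ until the final proof, and $\varphi$ is Euler's function. Periodic functions are viewed as random variables, and we write $\Pr$ for the density of a periodic set. Functions with pairwise coprime periods are then independent.

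\begin{proposition}\label{P:example}
Let $d\geq10$ be an integer and let $N_0\geq d^2$ exceed a suitable absolute constant. There are an integer $Q$, all of whose prime factors exceed $N_0$, and a function $f\geq0$ of period $Q$, such that
$$
\E f\leq2,\qquad\log^*(\max f)\lesssim\log^*N_0+d^{2d},\qquad\Pr\Big(\sup_NA_Nf\geq\frac{d}{32}\Big)\geq\frac1{256}.
$$
\end{proposition}
\begin{proof}
Let $\gamma=1/d$.

{\bf First step.} We define the building blocks. Suppose that $i\geq1$ and that $N_{i-1}$ is given. Put $\ell_i=N_{i-1}^2$. Let $q_i$ be the product of consecutive primes, starting from the first prime above $\ell_i$ and stopping as soon as
$$
\gamma_i:=\ell_i\,\varphi(q_i)/q_i\leq\gamma.
$$
Then $\gamma_i\geq\gamma(1-1/\ell_i)$. Set $Q_i=q_1\cdots q_i$ and $N_i=\lceil e^{Q_i}\rceil$. The $q_i$ are pairwise coprime. By Mertens' estimate, the logarithm of the largest prime factor of $q_i$ is $O(d\ell_i\log\ell_i)$. Hence
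\begin{equation}\label{E:tower}
\log^*N_i\leq\log^*N_{i-1}+O(1).
\end{equation}

For a function $h$ of period $q_i$, let $\nu_ih(x)$ be the average of $h(x+t)$ over the reduced classes $t$ modulo $q_i$. We define four functions of period $q_i$:
$$
\psi_i(x)=\varphi(q_i)\one_{x\bmod q_i\in[1,\ell_i]},\qquad Z_i=\nu_i\psi_i,\qquad\theta_i=\one_{Z_i=0},\qquad u_i=\nu_i\theta_i.
$$
Thus $Z_i(x)$ is the number of $t\in[1,\ell_i]$ with $(t-x,q_i)=1$, and $\E Z_i=\E\psi_i=\gamma_i$. Two distinct $t,t'\in[1,\ell_i]$ are distinct modulo every $p\mid q_i$, and $1-2/p\leq(1-1/p)^2$. So $\E Z_i(Z_i-1)\leq\gamma_i^2$. Writing $\beta_i=\Pr(Z_i\geq1)$, we get
\begin{equation}\label{E:Z}
\gamma-\gamma^2\leq\gamma_i-\gamma^2/2\leq\beta_i\leq\gamma_i,\qquad\E Z_i^2\leq\gamma+\gamma^2.
\end{equation}
The eigenvalue of $\nu_i$ on a character of order $q>1$ has modulus $1/\varphi(q)\leq1/\ell_i$. So $u_i$ has mean $1-\beta_i$ and standard deviation at most $1/\ell_i\leq\gamma^2$. Consequently
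\begin{equation}\label{E:u}
0\leq u_i\leq1,\qquad\E u_i^2\leq1-2\gamma+4\gamma^2,\qquad\E\big(u_i\one_{Z_i\geq1}\big)\geq\beta_i/2.
\end{equation}

Call $x$ \emph{regular} if, for every $i$, the equality $\theta_i(x)=1$ implies that $\theta_i(x+m)=1$ for $0\leq m\leq N_{i-1}$. If this fails for $i$, then $(t-x,q_i)=1$ for some $t\in(-N_{i-1},0]$. This has probability at most $N_{i-1}/\ell_i=1/N_{i-1}$. Below we use only finitely many indices $i$, and the set of $x$ that are not regular for them has density at most $2/N_0\leq1/256$.

{\bf Second step.} We assemble the blocks along a binary tree. Its \emph{nodes} are the words in the letters $L,R$ that have length less than $d^2$ and contain fewer than $d$ letters $R$. The children of a node $v$ are $vL$ and $vR$, and a child that is not a node is a \emph{leaf}. The number $K$ of nodes is at most $d^{2d}$. We identify the nodes with $1,\ldots,K$ in such a way that all nodes beginning with $vL$ are smaller than $v$, and all nodes beginning with $vR$ are larger than $v$.

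For a leaf $v$ let $f_v=b_v=1$. For a node $v$ let
$$
f_v=\theta_vf_{vL}+\psi_vf_{vR},\qquad b_v=u_vb_{vL}+Z_vb_{vR}.
$$
In each product the two factors have coprime periods. So $b_v(x)$ is the average of $f_v(x+t)$ over the reduced classes $t$ modulo the product of the $q_i$ in the subtree of $v$.

Let $f$ be the function attached to the empty word, and let $Q=Q_K$. We have $f\leq\prod_{i\leq K}(1+q_i)\leq N_K$, so \eqref{E:tower} gives the required bound for $\log^*(\max f)$. By \eqref{E:Z} we have $1\leq1-\beta_v+\gamma_v\leq1+\gamma^2/2$. Since the tree has depth $\gamma^{-2}$, it follows that
$$
1\leq\E f_v=\E b_v\leq e^{1/2}<2\quad\text{for all }v.
$$
Next we claim that $\E b_v^2\leq16$. This is clear for leaves. If it holds for both children of $v$, then \eqref{E:Z} and \eqref{E:u} give
$$
\E b_v^2\leq16(1-2\gamma+4\gamma^2)+8\gamma+16(\gamma+\gamma^2)\leq16,
$$
because $\gamma\leq1/10$. Using $\min(t,c)\geq t-t^2/(4c)$, we deduce that
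\begin{equation}\label{E:b}
\E\min(b_v,16)\geq3/4\quad\text{for all }v.
\end{equation}

{\bf Third step.} Every $x$ determines a path from the root to a leaf. At the node $v$ the path turns left if $Z_v(x)=0$, and right otherwise. Let $\mathcal{R}(x)$ be the set of nodes at which it turns right, and let
$$
Y(x)=\sum_{v\in\mathcal{R}(x)}u_v(x)\min(b_{vL}(x),16).
$$
Then $0\leq Y\leq16d$. The event that the path reaches $v$, the pair $(u_v,Z_v)$, and the function $b_{vL}$ are independent. So \eqref{E:u} and \eqref{E:b} give $\E Y\geq\frac38\E|\mathcal{R}|$.

Each turn is to the right with conditional probability at least $0.9\gamma$. Hence $|\mathcal{R}|$ stochastically dominates $\min(B,d)$, where $B$ is binomial with parameters $d^2$ and $0.9\gamma$. Therefore
$$
\E|\mathcal{R}|\geq\E B-\E B^2/(4d)\geq d/2.
$$
So $\E Y\geq3d/16$, and $\Pr(Y\geq d/16)\geq1/128$. It remains to show that $\sup_NA_Nf(x)\geq Y(x)/2$ whenever $x$ is regular and $Y(x)>0$.

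Fix such an $x$ and let $j=\max\mathcal{R}(x)$. The nodes of $\mathcal{R}(x)$ increase along the path, and the nodes at which the path turns left are all larger than $j$. By regularity, $\theta_v(x+m)=1$ at each of the latter nodes for $0\leq m\leq N_j$. Expanding $f$ along the path, we find that for $y=x+p$ with $p\leq N_j$
$$
f(y)\geq\sum_{v\in\mathcal{R}(x)}\theta_v(y)f_{vL}(y)\prod_{\substack{v'\in\mathcal{R}(x)\\ v'<v}}\psi_{v'}(y).
$$
The right side has period $Q_j$ in $y$, and the factors in each term have pairwise coprime periods. Since $Q_j\leq\log N_j$ and $N_j$ is large, the Siegel-Walfisz theorem \cite[Chapter~5]{IK} shows that every reduced class modulo $Q_j$ contains at least $\pi(N_j)/(2\varphi(Q_j))$ primes up to $N_j$. Hence
$$
A_{N_j}f(x)\geq\frac12\sum_{v\in\mathcal{R}(x)}u_v(x)b_{vL}(x)\prod_{\substack{v'\in\mathcal{R}(x)\\ v'<v}}Z_{v'}(x)\geq\frac{Y(x)}2,
$$
because $Z_{v'}(x)\geq1$ for $v'\in\mathcal{R}(x)$.
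\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:counter}]
We choose integers $d_s\geq2^s$ inductively, together with functions $f^{(s)}$ of period $Q^{(s)}$ given by Proposition~\ref{P:example} for $d=d_s$. At stage $s$ we take for $N_0$ the least admissible integer that exceeds all previous periods, so that the periods are pairwise coprime. With the previous choices fixed, $\log^*(\max f^{(s)})\lesssim d_s^{2d_s}$ for large $d_s$. By the assumption on $\omega$, this implies that $\omega(\max f^{(s)})=o(d_s)$ as $d_s\to\infty$. So we can arrange that
$$
\omega(\max f^{(s)})\leq4^{-s}d_s.
$$

Let $X=\prod_s\Z/Q^{(s)}\Z$ with Haar measure $\mu$, and let $T$ add $1$ to every coordinate. This rotation is ergodic, because the periods are pairwise coprime. Define
$$
F(x)=\sup_s\,2^sd_s^{-1}f^{(s)}(x_s).
$$
The terms in this supremum have summable integrals, so they tend to $0$ a.e. and the supremum is attained. Since $2^s/d_s\leq1$, we get
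$$
\int F\,\omega(F)\,d\mu\leq\sum_s2^sd_s^{-1}\cdot\E f^{(s)}\cdot\omega(\max f^{(s)})\leq\sum_s2^{1-s}<\infty.
$$

The events $\{x\colon\sup_NA_Nf^{(s)}(x_s)\geq d_s/32\}$ are independent, and each has measure at least $1/256$. By the Borel-Cantelli lemma, a.e. $x$ belongs to infinitely many of them. On the $s$-th event we have $\sup_NA_NF(x)\geq2^s/32$. Every $A_NF$ is finite a.e., and so $\limsup_{N\to\infty}A_NF(x)=\infty$ for a.e. $x\in X$.
\end{proof}

\end{document}
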